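\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\VV}{\mathbb V}\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cD}{\mathcal D}
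\newcommand{\cA}{\mathcal A}\newcommand{\cR}{\mathcal R}\newcommand{\cH}{\mathcal H}
\newcommand{\sS}{\mathscr S}\newcommand{\bG}{\mathbf G}\newcommand{\bK}{\mathbf K}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\dR}{\mathrm{dR}}\newcommand{\rig}{\mathrm{rig}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fS}{\mathfrak S}

\title{Integral Canonical Models of Shimura Varieties\\ at All Hyperspecial Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every Shimura variety has an integral canonical model, in the sense of Madapusi--Youcis, at every prime of hyperspecial level. The model is a smooth separated algebraic space of finite type to which the $p$-adic shtuka of the generic fibre extends. This holds for all types, including $E_6$ and $E_7$, for all $p$, and without any compactness assumption. We also prove a N\'eron--Ogg--Shafarevich criterion: a $p$-adic point extends to the model if and only if it is potentially crystalline, if and only if it is potentially unramified at one $\ell\neq p$.
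\end{abstract}

\tableofcontents

\section{Introduction}
In its shortest form, the result of this paper is:

\begin{thm}
Let $S$ be a Shimura variety whose level is hyperspecial at $p$ and neat away from $p$. Then $S$ has a smooth integral canonical model at every place above $p$, and the $p$-adic shtuka of $S$ extends to this model.
\end{thm}

Good reduction at hyperspecial primes was suggested by Langlands \cite{Lan} and made into a precise conjecture by Milne \cite{Mil}. We use the finite-level formulation of Madapusi--Youcis \cite{MY}, in which a model is an algebraic space. Theorem~\ref{main} gives the full statement.

\subsection*{Good reduction without a moduli problem}
Let $(\bG,X)$ be a Shimura datum with reflex field $E$, let $v\mid p$ be a place of $E$, and put $\cO=\cO_{E,(v)}$. Let $\bK=\bK_p\bK^p$ with $\bK_p$ hyperspecial and $\bK^p$ neat, and let $S=\mathrm{Sh}_{\bK}(\bG,X)$. Write $\bG^c$ for the cuspidal quotient of $\bG$ and $\cG$ for its reductive model over $\ZZ_p$. The variety $S$ carries a pro-\'etale $\cG(\ZZ_p)$-torsor $\PP$. A faithful self-dual $\QQ$-representation of $\bG^c$, fixed from now on, gives $\ell$-adic local systems $\VV_\ell$ on $S$.

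In the absence of abelian varieties, the role of $p$-divisible groups is played by the \emph{apertures} of Gardner--Madapusi \cite{GM}. These are prismatic $F$-gauges with $\cG$-structure and minuscule type.

\begin{thm}\label{main}
There is a smooth separated algebraic space $\sS$ of finite type over $\cO$, with generic fibre $S$, having the following properties.
\begin{enumerate}[(1)]
\item The $p$-adic completion $\widehat\sS$ carries an aperture with \'etale realization $\PP$, and its classifying map is formally \'etale.
\item The normalization of $\sS$ in any Shimura variety of level $\bK_p\bK'^p$, with $\bK'^p\subset \bK^p$, is finite \'etale over $\sS$.
\item Let $L/E_v$ be a complete discretely valued field with perfect residue field. For $x\in S(L)$ the following are equivalent:
\begin{enumerate}[(a)]
\item $x\in\sS(\cO_L)$;
\item $\PP_x$ is crystalline;
\item $\PP_x$ is potentially crystalline;
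\item $\VV_{\ell,x}$ is unramified for all $\ell\ne p$;
\item $\VV_{\ell,x}$ is potentially unramified for one $\ell\neq p$.
\end{enumerate}
\end{enumerate}
\end{thm}

Property (1) together with the equivalence of (a), (b) and (c) is the definition of an \emph{integral canonical model} in \cite[\S1.1]{MY}. By (2) the model is \emph{limpid} in the sense of \cite[\S1.2]{MY}. We do not prove that $\sS$ is a scheme, which Milne's formulation also asks for.

\begin{cor}
\begin{enumerate}[(1)]
\item The model is unique and functorial. As $\bK^p$ varies, the models form a finite \'etale tower with an action of $\bG(\mathbb A_f^p)$, and every $L$-point of the limit extends to $\cO_L$.
\item Let $T$ be a smooth separated $\cO$-scheme. A map $T_E\to S$ extends to $T\to\sS$ if and only if $\PP$ is crystalline at every $\cO_L$-point of $T$.
\item All Newton strata of the special fibre are non-empty. The $\mu$-ordinary locus is dense, and its closed points have canonical CM lifts.
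\end{enumerate}
\end{cor}
\begin{proof}
Uniqueness, functoriality and (3) are proved in \cite{MY} for all limpid integral canonical models. The rest of (1) follows from Theorem~\ref{main}(2),(3). By \cite{MY}, a map as in (2) extends if and only if the pullback of $\PP$ comes from an aperture on $\widehat T$. So (2) follows from (A4) and Proposition~\ref{purity} below. (For $p>3$, this deduction of (2) is in \cite{MY}.)
\end{proof}

\subsection*{Shtukas and earlier constructions}
The torsor $\PP$ is de Rham \cite{LZ}, so it defines a shtuka on $S$. Pappas--Rapoport \cite{PR} proposed to characterize integral models by the extension of this shtuka. G\"uthge \cite{Gut} showed that shtukas on a formal scheme are the same as perfect-prismatic $F$-crystals. In particular, restricting the aperture in Theorem~\ref{main} to perfect prisms extends the shtuka over $\widehat\sS$. These comparisons describe what should live on a model. The remaining problem is to produce the model, and this was known in the following cases:
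\begin{enumerate}
\item Abelian type, by Kisin \cite{Kis10}, and by Kim--Madapusi \cite{KM} for $p=2$. The prismatic description of these models is due to Imai--Kato--Youcis \cite{IKY2}.
\item Pre-abelian type with $p>2$, by Madapusi--Youcis \cite{MY}.
\item Arbitrary type with $p$ larger than an unspecified bound, by Bakker--Shankar--Tsimerman \cite{BST}; see also \cite{MY}.
\end{enumerate}
The first two cases rest on moduli of abelian varieties. The third starts by spreading out $S$, which gives no information at a prescribed prime. We use neither method.

\subsection*{Proof Strategy}
If $\sS$ exists, each of its residue discs is the deformation space of an aperture. We first construct these discs inside $S$. The Gauss--Manin connection gives a \emph{formal} map from a deformation space to $S$, and we must show that it converges on the whole open polydisc.

At $\mu$-ordinary points we use Dwork's Frobenius trick: the map converges on a small disc of uniform radius, and a Hecke operator $\Phi$ at $p$ enlarges the radius to $1$. At other points we use a non-linear form of Dwork's transfer principle. The Hodge--Tate period map is a uniform limit of finite maps. This gives a maximum principle, which bounds the Taylor coefficients by their values at the Gauss point of the disc, and that point is $\mu$-ordinary. We call the resulting maps \emph{tubes}.

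We then study the action of $\Phi$ on the Gauss points of tubes, which are divisorial valuations on $S$. Forward iteration shows that potentially unramified points are potentially crystalline. Backward iteration shows that the Gauss point of a crystalline tube comes from a periodic point of $\Phi$. Periodic points are special, so the reciprocity law controls their ramification. Finally, we spread tubes out to smooth charts and glue these in the manner of a N\'eron model.

Several ingredients have precedents. Lemma~\ref{rigidity} is a uniform relative of Shimizu's local monodromy theorem \cite{Shi}. Proposition~\ref{purity} is modelled on Vasiu--Zink \cite{VZ}, and Lemma~\ref{ladic} on Imai--Mieda \cite{IM}. The use of $\Phi$ near the ordinary locus follows Scholze \cite{Sch15}. Frobenius lifts and CM canonical lifts on models already known to exist appear in \cite{BST,MY,Nath}. Gluing by normalization adapts the uniqueness argument of Pappas used in \cite{MY}, and compatibility of canonical local systems was studied in \cite{KP}.

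\subsection*{Structure of the paper}
Section~2 treats apertures and Section~3 the Hodge--Tate period map. Tubes are constructed in Section~4 and their Gauss points are studied in Section~5. Section~6 assembles the model.

\subsection*{Notation and conventions}
We assume $d=\dim S>0$; for $d=0$ the theorem is class field theory. Put $F=E_v$. It is unramified over $\QQ_p$, with residue field $\FF_q$, $q=p^r$. We write $\breve F$ for its completed maximal unramified extension and $\sigma$ for the arithmetic Frobenius. From now on $L$ denotes a complete discretely valued extension of $F$ with algebraically closed residue field $k$, of any size, and $C$ denotes a complete algebraically closed extension.

Put $G=\cG_{\QQ_p}$ and $K=\cG(\ZZ_p)$. The total space $S_\infty=\varprojlim S_n$ of $\PP$ has a Hecke action of $\bG(\QQ_p)$, written on the left. Choose a Borel pair over $\ZZ_p$. Let $\mu$ be the dominant cocharacter over $\cO_F$ attached to $X$, and let $Q,Q^-$ be the parabolics on which it has weights $\ge0$ and $\le0$. The sign of $\mu$ is chosen so that Hodge--Tate filtrations have type $Q$ and Hodge filtrations have type $Q^-$. Let $\Fl=G/Q$, with base point $y_0$. Put
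\[\lambda=\sum_{i<r}\sigma^i\mu,\qquad \gamma=\lambda(p)\in\bG(\QQ_p).\]
Let $P=MN\subset\cG$ be the standard parabolic attached to $\lambda$. It is the intersection of the Galois conjugates of $Q$, and $\mu$ is central in $M$. Conjugation by $\gamma$ is an endomorphism $c$ of $P$, and $[P(\ZZ_p):cP(\ZZ_p)]=q^d$.

We use the same letter for a variety and its analytification. Points are Berkovich points over $F$ unless stated otherwise, and a subset of $S$ is \emph{bounded} if it lies in a quasi-compact open. The generic fibre of the $p$-adic completion of a scheme $V$ is $V^\rig$. A \emph{v-function} is a section of the structure sheaf on the v-site.

\section{The schematic side}
\subsection{Apertures}
Apertures of type $\mu$ are defined in \cite{GM} for $\cG$ and also for $P$, functorially in the group. An aperture has a crystalline \'etale realization, whose filtered connection is its de Rham realization. We use the following results.

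\begin{enumerate}[({A}1)]
\item \cite{GM,MY,Wor} An aperture over a perfect field $k$ has universal deformation ring $W(k)[[t_1,\dots,t_d]]$, with tangent space $\Lie\cG/\Lie Q^-$. An aperture on a smooth formal scheme has formally smooth (resp.\ \'etale) classifying map if and only if its Kodaira--Spencer map is surjective (resp.\ bijective). If it is surjective we call the aperture \emph{versal}. A versal family is $\mu$-ordinary on a dense open of the special fibre. Over an algebraically closed field there is exactly one $\mu$-ordinary aperture, and it is recognized by its Newton point.
\item \cite[\S1.5]{MY} Over a normal flat base, the \'etale realization is fully faithful.
\item A crystalline $K$-torsor of type $\mu$ over $L$ comes from an aperture over $\cO_L$ \cite{IKY1,IKY2}. For a semistable one there is still an aperture over $\cO_L$, together with an isomorphism of the underlying $K$-sets which respects the Hodge--Tate filtrations and identifies the de Rham fibres over $L$.

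Indeed, a semistable torsor has a Breuil--Kisin module with $\cG$-structure and type $\mu$, which determines its Breuil--Kisin--Fargues module and its de Rham fibre \cite{Kis06,Kis10,DL}. Every such module comes from an aperture \cite{Ito,IKY2}.
\item \cite{GY,Moon} Let $V$ be smooth over $\cO_L$, or over the integers of a finite extension of $F$. A local system on $V^\rig$ is crystalline if it is crystalline at all classical points reducing into some dense open of the special fibre.
\end{enumerate}

\subsection{Purity over an unramified base}
\begin{prop}\label{purity}
Let $V$ be smooth over $\cO_F$. Every crystalline $K$-torsor of type $\mu$ on $V^\rig$ comes from an aperture.
\end{prop}
\begin{proof}
By \cite{GR,DLMS,IKY1} the torsor comes from an analytic prismatic $F$-crystal with $\cG$-structure. By \cite{IKY1,IKY2} it suffices to extend the resulting $\cG$-torsor across $V(p,I)$ on a Breuil--Kisin prism. The extension then has type $\mu$, because the minuscule Schubert cell is closed.

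Extendability is flat local. By induction on the codimension we reduce to the following claim. Let $\fS=W(k)[[t_1,\dots,t_b,u]]$, with $\varphi$ raising the variables to the $p$-th power. Let $\mathcal E$ be a $\cG$-torsor on the punctured spectrum, with an isomorphism $\varphi^*\mathcal E\cong\mathcal E$ away from $u=p$ that has relative position $\mu$ along $u=p$. Then $\mathcal E$ is trivial.

For $b=0$ this is purity for reductive torsors in dimension two. For $b\ge1$, the Lefschetz property \cite[X.2.1]{SGA2} reduces the claim to triviality on all infinitesimal neighbourhoods of a regular hyperplane. For $b\ge2$ use $t_b=0$: the torsor is trivial there by induction, and $H^1(\cO)$ vanishes on that punctured spectrum.

For $b=1$ use the hyperplane $p=0$. The torsor is trivial on the punctured spectrum $\mathcal U$ of $k[[t,u]]$. Suppose it is trivial modulo $p^n$. Since $\fS/p^n=W_n(k)[[t]][[u-p]]$, its Frobenius defines a $W_n(k)[[t]]$-point of the affine Grassmannian. This point lies in the closed subscheme $\mathrm{Gr}_\mu$ after inverting $t$, hence everywhere. So the Frobenius is $g\mu(u-p)^{\pm1}g'$ with $g,g'\in\cG(\fS/p^n)$, and lifts to an element $\phi$ of the same form over $\fS$.

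The obstruction to triviality modulo $p^{n+1}$ is a class $e\in H^1(\mathcal U,\fg)$, where $\fg=\Lie\cG\otimes\cO_{\mathcal U}$. Locally, the Frobenius modulo $p^{n+1}$ is $(1+p^nx)\phi$ with $x\in\mathfrak l:=\fg+\Ad(\phi)\fg$, because it has type $\mu$. Hence $e=\Ad(\phi)\varphi^*e$ in $H^1(\mathcal U,\mathfrak l)$. As $\mu$ is minuscule, $u\mathfrak l\subset\Ad(\phi)\fg$.

Let $\mathfrak a$ be the annihilator of $e$. It follows that $u\mathfrak a$ kills $\varphi^*e$. By flatness of Frobenius, this says $u\mathfrak a\subset\mathfrak a^{[p]}$. Write $\mathfrak a+(u)=(u,t^m)$. Then $\mathfrak a^{[p]}\subset(u^2,t^{pm})$, so $ut^m\in(u^2,t^{pm})$. This forces $m=0$, that is, $e=0$.
\end{proof}

\subsection{The ordinary disc}
Let $\cA_0$ be the $\mu$-ordinary aperture over $\FF_q$ induced from the torus $Z(M)^\circ$, normalized so that the $r$-th iterate of its Frobenius is $\gamma^{\pm1}$. Let $\cO_F[[t]]$ be its deformation ring, with the $Z(M)^\circ$-valued lift as origin. Write $D$ for the associated open polydisc and $\PP_D$ for the torsor on it.

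\begin{prop}\label{orddisc}
\begin{enumerate}[(1)]
\item $\PP_D$ has a reduction $\PP_D^P$ to $P(\ZZ_p)$, on which the Hodge--Tate filtration is $y_0$.
\item There is an endomorphism $\Phi_D$ of $\Spf\cO_F[[t]]$ which fixes the origin, lifts the $q$-Frobenius, and satisfies $\Phi_D^*\PP_D^P\cong c_*\PP_D^P$.
\item The induced map $D\to cP(\ZZ_p)\backslash\PP_D^P$ is an isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
Since $P$ contains the unipotent radical of $Q$, the smooth deformation spaces of $\cA_0$ as a $P$-aperture and as a $\cG$-aperture have the same tangent space. So they coincide. This gives (1), as $P\subset Q$. Let $\Phi_D$ classify the pushout of the universal $P$-aperture along $c$.

Modulo $p$, the $P$-structure refines the conjugate filtration. So the Frobenius of the associated $F$-crystal $\mathcal E$ identifies $\varphi^*\mathcal E$ with the pushout of $\mathcal E$ along conjugation by a Galois conjugate of $\mu(p)$. Iterating $r$ times gives an isomorphism $(\varphi^r)^*\mathcal E\cong c_*\mathcal E$, which is the identity at the closed point. Over $\FF_q[[t]]$ the $F$-crystal determines the aperture, its Nygaard filtration being the saturated one. This proves (2).

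Both sides in (3) are finite of degree $q^d$ over $D$, so it suffices to show injectivity on classical points. If $y$ and $y'$ have the same image, there is an isomorphism $\PP^P_y\cong\PP^P_{y'}$ whose pushout along $c$ is the identity. By (A2) it comes from an isomorphism of apertures. This is the identity on $\cA_0$, since $c$ is injective on $P(W(k))$. Hence $y=y'$.
\end{proof}

\section{The adic side}
\subsection{Matches}
Let $\PP_Z$ be a de Rham $K$-torsor of type $\mu$ on a smooth rigid space $Z$. It has a Hodge--Tate period map $\pi\colon\PP_Z\to\Fl$ and a filtered $G$-torsor with connection $(\cD,\Fil,\nabla)$. There are two lattices in $\PP_Z\times^K G(\BB_\dR)$ \cite{Sch13}: the trivial lattice $\MM$, and $\MM_0=(\cD\otimes\cO\BB_\dR^+)^\nabla$, which reduces to $\cD\otimes\widehat\cO$.

Since $\mu$ is minuscule, $\MM_0$ is determined by $(\MM,\pi)$, and $\MM$ is determined by $(\MM_0,\Fil)$. In particular $(\cD,\Fil)\otimes\widehat\cO$ is pulled back from $\Fl$ along $\pi$. For an aperture over a power series ring $R$, this description holds on all of $\Spa(R[1/p],R)$, by evaluation on perfect prisms.

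Let $S^*$ be the minimal compactification and $\bar S$ a smooth projective toroidal one with normal crossings boundary. Write $S_n^*,\bar S_n$ for their normalizations in $S_n$, and $S_\infty^*,\bar S_\infty$ for the limits as diamonds. The bundle $\omega=\det\Omega^1_{\bar S}(\log)$ descends to an ample bundle on $S^*$. We use two facts.
\begin{enumerate}[(B1)]
\item \cite{DLLZ}; see also \cite[\S4.4]{BP} and \cite{RC}. On $S$, the triple $(\cD,\Fil,\nabla)$ is the usual automorphic one, compatibly with Hecke operators. It extends to $\bar S$ with logarithmic poles and bijective logarithmic Kodaira--Spencer map. The map $\pi$, and the description of $(\cD,\Fil)\otimes\widehat\cO$ as a pullback, extend to $\bar S_\infty$. Over $C$ we have $\pi^*\cO(1)\cong\omega$, where $\cO(1)$ is the anticanonical bundle of $\Fl$.
\item \cite{Pink} If an arc $\Spec C((z))\to S$ does not extend to $C[[z]]$, then $\PP$ and all $\VV_\ell$ have infinite monodromy along it.
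\end{enumerate}

\begin{defn}
A \emph{match} between $y\in Z(C)$ and $x\in S(C)$ is an isomorphism of $K$-sets $\alpha\colon\PP_{Z,y}\to\PP_x$ that commutes with $\pi$.
\end{defn}

A match induces a filtered isomorphism $\cD_y\cong\cD_x$. Since the Kodaira--Spencer map of $S$ is bijective, there is a unique map of formal neighbourhoods
\[\theta_\alpha\colon\widehat Z_y\to\widehat S_x\]
for which the horizontal extension of this isomorphism respects the filtrations.

\subsection{Approximating the Hodge--Tate period map}
\begin{lem}\label{approx}
\begin{enumerate}[(1)]
\item v-functions and v-sections of $\omega$ descend along $\bar S_\infty\to S_\infty^*$ and its base changes. In particular $\pi$ descends to $S^*_\infty$.
\item A v-function on a cofiltered limit of affinoids is a uniform limit of functions on finite covers of these affinoids. The same holds for finite covers of $\Spa(R[1/p],R)$ with $R=\cO_L[[t]]$.
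\item A v-section of $\omega$ on $\bar S_{\infty,C}$ is a uniform limit of algebraic sections on finite covers $S'\to\bar S_C$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The map is a v-cover whose geometric fibres are limits of connected proper varieties. On these, v-functions are constant, by the primitive comparison theorem in degree zero \cite{Sch13}.

(2) The limit of all the finite covers is affinoid perfectoid, and the functions from finite levels are dense in its ring of functions.

(3) Let $S'$ run through the normal finite covers of a component, choose compatible roots of $\omega$ on them, and form
\[\varinjlim_{S'}\ \bigoplus_{j\in\QQ_{\ge0}}H^0(S',\omega^j).\]
Homogeneous elements of this ring have $p$-th roots. So its completion for the supremum norm on the unit disc bundle of $\omega^{-1}$ is perfectoid. A v-section of $\omega$ is a v-function on the limit of the disc bundles. As in (1) it descends to the limit of the unit balls in the affine cones, so it lies in this perfectoid ring. Being homogeneous of degree one, it lies in the closure of the degree one part.
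\end{proof}

Fix a basis $z_0,\dots,z_m$ of $H^0(\Fl,\cO(1))$ consisting of $\mu$-weight vectors, such that $z_0$ is invertible on the big cell around $y_0$ and $z_1/z_0,\dots,z_d/z_0$ are linear coordinates there. The remaining $z_j/z_0$ are homogeneous of degree at least $2$ in these coordinates.

\begin{prop}[Maximum principle]\label{maxp}
Let $Y$ be a closed polydisc over $C$ in the deformation space of an aperture, and let $T_Y=K\backslash(S_\infty^*\times_{\Fl}\PP_Y)$. The absolute value of a v-function on $T_Y$ attains its maximum above the Gauss point of $Y$.
\end{prop}
\begin{proof}
On the limit of all finite covers $Y'$ of $Y$, the map $\pi$ lifts to a map $g$ to $G$. Indeed, the obstruction is a $Q$-torsor. Its Levi quotient comes from the graded de Rham realization, which is trivial, and the limit is affinoid perfectoid. Put
\[w_j(x,y)=z_j\bigl(g(y)^{-1}\pi(x)\bigr).\]
The preimage of $T_Y$ is cut out by $w_1=\dots=w_m=0$.

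Let $\varepsilon>0$ be small. By Lemma~\ref{approx} we can approximate the $w_j$, with relative error at most $\varepsilon^2$, by analytic sections $w_j'$ of $\omega$ on some $S'^*\times Y'$. Here $S'^*$ is the normalization of $S^*$ in $S'$. These sections generate the ample bundle $\omega$, so
\[A=\{|w_j'|\le\varepsilon|w_0'|\ \text{ for }1\le j\le m\}\]
is finite over the product of $Y'$ with the $m$-dimensional polydisc of radius $\varepsilon$. On $A$ we have $|w_j'/w_0'|<\varepsilon$ for $j>d$, by the choice of basis. Hence $A$ is already finite over the product of $Y$ with the $d$-dimensional polydisc of radius $\varepsilon$. Since $A$ has pure dimension $2d$, its Shilov boundary lies above the Gauss point of $Y$. The same holds for its equidimensional finite covers.

The preimage of $T_Y$ is the limit of the affinoids $A$. Approximate the given v-function by a function on a finite cover of one of them, using Lemma~\ref{approx}(2). Above each smaller $A$, this function attains its maximum over the Gauss point of $Y$. The claim follows by compactness.
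\end{proof}

\begin{const}\label{Phi}
Let $J\subset S^*$ be the image of $\pi^{-1}(y_0)$, and put $J^\circ=J\cap S$. For $a\ge1$ let $\Omega\subset\Fl$ be the polydisc $\{y\equiv y_0\bmod p^a\}$. Its $K$-translates are equal or disjoint, and its stabilizer is $\Gamma=\{g\in K: g\bmod p^a\in P\}$. Fix $a$ so large that $\gamma\Gamma\gamma^{-1}\subset K$.

Put $W=\Gamma\backslash\pi^{-1}(\Omega)\subset S^*$. By Lemma~\ref{approx}(3), the preimage of $W$ in some $S'^*$ is a disjoint union of affinoids. So $W$ is a normal affinoid over $F$.

The element $\gamma^{-1}$ contracts the big cell to $y_0$. The image $W_1$ of $\pi^{-1}(\gamma^{-1}\Omega)$ lies in the interior of $W$, and equals $(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\pi^{-1}(\gamma^{-1}\Omega)$. So $\gamma$ induces a finite map
\[\Phi\colon W_1\to W\]
of degree $q^d$. The Iwahori decomposition of $\Gamma$ gives $\Phi^{-1}(J)=J=\bigcap_n\Phi^{-n}(W)$. On $J^\circ$, the torsor $\PP$ has the reduction $\PP^P=\pi^{-1}(y_0)$, and $\Phi$ is the finite \'etale cover $cP(\ZZ_p)\backslash\PP^P$. The map $\Phi$ preserves $\PP[1/p]$, $\cD$ and $\VV_\ell$.
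\end{const}

\subsection{Matches extend to discs of uniform radius}
\begin{lem}\label{rigidity}
There are $n_0\geq1$ and $\rho_0>0$, depending only on $p$ and $d$, with the following property. Let $\LL$ be a $\ZZ_p$-local system on the closed unit polydisc of dimension $d$ over $C$. Assume that $\LL/p^{n_0}$ is trivial and that $\LL\otimes\BB_\dR$ has a basis of global sections. Let $s$ be a global section of $\LL\otimes\BB_\dR^+$ whose value at the origin lies in $\LL$. Then $s$ lies in $\LL$ on the polydisc of radius $\rho_0$.
\end{lem}
\begin{proof}
Let $u_i$ be the coordinates and put $U_i=1+u_i$. Restrict to the torus $|U_i|=1$. Let $\mathbb T_\infty$ be its cover by $p$-power roots of the $U_i$, with group $\Lambda=\ZZ_p^d$ generated by $g_1,\dots,g_d$.

Put $\tau=\log[\epsilon]$. Let $\infty_0\in\mathcal Y_{(0,\infty)}$ be the point of the untilt, and let $\infty_1$ be its Frobenius translate at which $[\epsilon]-1$ does not vanish and which is adjacent to it. Choose a closed interval $I$ whose annulus contains $\infty_0,\infty_1$ in its interior and no other zero of $\tau$. Put $B=\BB_I(C)$.

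The ring $\BB_I(\mathbb T_\infty)$ is the completed sum of the modules $B[U^\flat]^a$, $a\in\ZZ[1/p]^d$. Let $B_0$ be the part with $a\in\ZZ^d$. For $b\in\ZZ[1/p]\setminus\ZZ$, the element $[\epsilon^b]-1$ divides $[\epsilon^{1/p}]-1$ in $A_{\inf}$, and the latter is a unit of $B$. So on every other summand some $g_i-1$ has a uniformly bounded inverse.

For $n_0$ large, almost purity gives a basis of $M_\infty=(\LL\otimes\BB_I)(\mathbb T_\infty)$ on which $\Lambda$ acts by matrices close to $1$. The Tate--Sen approximation argument \cite{BC,KL} changes it to a basis with the same property which spans a $\Lambda$-stable $B_0$-module $M_0$. Moreover $M_\infty/M_0$ has no invariants, even modulo powers of $\tau$. The operators $\partial_i=\log g_i$ converge on $M_0$, with norm bounded in terms of $p$, and $\partial_i[U_j^\flat]=\delta_{ij}\tau[U_j^\flat]$.

Complete at $\infty_0$ or at $\infty_1$. The given basis of $\LL\otimes\BB_\dR$, or its Frobenius translate, is $\Lambda$-invariant. It is therefore a basis of $\widehat M_0[1/\tau]$, and it is killed by the $\partial_i$. Since $\partial_iB_0\subset\tau B_0$, there is an $h$ such that
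\[\partial^mM_0\subset\tau^{|m|-h}M_0\qquad\text{for all }m\in\mathbb N^d.\]
Division by $\tau$ increases norms by at most a constant factor. So for $e\in M_0$ the series
\[\tilde e=\sum_m\frac{(-\log[U^\flat])^m}{m!}\,\frac{\partial^me}{\tau^{|m|}}\]
converges, with poles of order at most $h$, wherever $\|[U^\flat]-1\|$ is below a constant depending only on $p$. For a suitable fixed $n$, this holds on the locus $|U_i^{1/p^n}-1|\le|p|^2$. That locus is a $p^n\Lambda$-torsor over a polydisc $\mathbb D$ of fixed radius $\rho_0$. The sum $\tilde e$ is $p^n\Lambda$-invariant and agrees with $e$ at $U^\flat=1$.

Choose $e$ with value $s(0)$ there. Then $\tilde e\in H^0(\mathbb D,\LL\otimes\BB_I[1/\tau])$. We have $H^0(\mathbb D,\BB_\dR)=B_\dR(C)$, so a section of $\LL\otimes\BB_\dR$ on $\mathbb D$ is determined by its value at the origin. Hence $\tilde e$ expands to $s$ at $\infty_0$ and to $\varphi(s)$ at $\infty_1$. So $\tilde e$ has no poles, and it agrees with $\varphi(\tilde e)$ on the overlap of their domains. It therefore defines a section of $(\LL\otimes\BB_{(0,\infty)})^{\varphi=1}=\LL[1/p]$. This section lies in $\LL$ because $\mathbb D$ is connected.
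\end{proof}

\begin{prop}\label{local}
There is $\rho>0$ with the following property. Let $\alpha$ be a match between $y\in D(C)$ with $|y|\le|p|$ and any $x\in S(C)$. Then $\theta_\alpha$ extends to an open immersion of the polydisc of radius $\rho$ around $y$, and $\alpha$ extends over it to an isomorphism of torsors commuting with $\pi$. For $x$ in a bounded set, these immersions are uniformly bi-Lipschitz.
\end{prop}
\begin{proof}
Cover $\bar S$ by finitely many affinoids which trivialize $(\cD,\Fil)$ and have \'etale coordinates $q_1,\dots,q_d$ with boundary $q_1\cdots q_b=0$. Around $x$ use the logarithmic coordinates $u_i$ given by
\[q_i=q_i(x)(1+u_i)\quad(i\le b),\qquad q_i=q_i(x)+u_i\quad(i>b).\]
On a polydisc $|u|\le\rho_1$, with $\rho_1$ independent of $x$, the following hold.
\begin{itemize}
\item $\PP$ is trivial modulo $p^{n_0}$. Indeed, by Abhyankar's lemma the corresponding cover becomes \'etale over the whole chart after extracting roots of $q_1,\dots,q_b$.
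\item The connection is trivial, and its period map is a uniformly bi-Lipschitz open immersion. This follows from (B1), since the connection matrices in the coordinates $u$ are uniformly bounded.
\item $\MM_0$ is constant. Indeed, the trivialization of $\nabla$ is the restriction of a horizontal isomorphism between the two pullbacks of $\cD$ to a neighbourhood of the diagonal of $S\times S$, defined over $F$.
\end{itemize}
The same statements hold around $y$. The matrix of $\cD_y\cong\cD_x$ and its inverse are bounded independently of the match, because they are v-functions on finitely many quasi-compact diamonds. So $\theta_\alpha$ extends, with the stated bounds, to a polydisc of uniform radius.

On this polydisc, $\alpha$ extends to a constant isomorphism between the two lattices $\MM_0$. By the definition of $\theta_\alpha$ it respects $\Fil$, hence also the lattices $\MM$. Apply Lemma~\ref{rigidity} to it in a faithful representation of $\cG$. The resulting isomorphism of torsors respects both lattices, so it commutes with $\pi$.
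\end{proof}

\section{Construction of tubes}
\subsection{Case I: ordinary points}
\begin{thm}\label{ordtube}
Let $\alpha$ be a match between $y\in D(C)$ and $x\in S(C)$. Then $\theta_\alpha$ extends to a map $\Theta\colon D_C\to S_C$, and $\alpha$ extends to an isomorphism $\PP_D\cong\Theta^*\PP$ commuting with $\pi$.
\end{thm}
\begin{proof}
By Proposition~\ref{orddisc}(1), $x\in J^\circ$ and $\alpha$ respects the reductions to $P(\ZZ_p)$. Pushout along $c^n$ gives a match $\alpha_n$ between $\Phi_D^ny$ and $\Phi^nx$.

Let $D'\subset D$ be a closed polydisc containing $y$. Since $\Phi_D$ lifts Frobenius and fixes the origin, for large $n$ it maps $D'$, after $n$ iterations, into the polydisc on which Proposition~\ref{local} extends $\alpha_n$. Consider the composite
\[\PP_D^P|_{D'}\longrightarrow(\Phi_D^n)^*\PP^P_D|_{D'}\xrightarrow{\ \alpha_n\ }S_\infty\xrightarrow{\ \gamma^{-n}\ }S_\infty .\]
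It is $P(\ZZ_p)$-equivariant and lands in $\pi^{-1}(y_0)$. So it descends to a map $D'\to S$ together with an isomorphism of torsors. Its germ at $y$ is $\theta_\alpha$, because $\Phi_D$ and $\gamma$ respect filtered connections. Hence these maps glue as $D'$ grows.
\end{proof}

We call such a $\Theta$ an \emph{ordinary tube}. Its image lies in $J^\circ$. Every point of $J^\circ$ matches the origin of $D$, so it lies in an ordinary tube. If $x$, $y$ and $\alpha$ are defined over $L$, then so is the tube.

\begin{cor}\label{cart}
Let $\Theta$ be an ordinary tube. There are ordinary tubes $\Theta_1$ and $\Theta_{-1}$, defined over the same field, such that $\Phi\Theta=\Theta_1\Phi_D$ and $\Phi\Theta_{-1}=\Theta\Phi_D$. The second square is cartesian.
\end{cor}
\begin{proof}
The first identity holds on germs. For the second, Proposition~\ref{orddisc}(3) identifies the pullback of $\Phi\colon J^\circ\to J^\circ$ along $\Theta$ with $\Phi_D$.
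\end{proof}

\subsection{Case II: arbitrary classical points}
Let $R_0=W(k)[[t]]$ be the deformation ring of an aperture over $k$. Put $R=R_0\otimes_{W(k)}\cO_L$ and $Y=\Spec R[1/p]$, and let $C$ be the completed algebraic closure of $L$.

\begin{thm}\label{tube}
Let $\alpha$ be a match over $C$ between $y\in Y(L)$ and $x\in S(L)$, such that $\cD_y\cong\cD_x$ is defined over $L$. Then $\theta_\alpha$ is the germ of a morphism $\Theta\colon Y\to S$ which is \'etale on the open polydisc. Over $\cO_C[[t]][1/p]$, the match extends to an isomorphism $\PP_Y\cong\Theta^*\PP$. It commutes with $\pi$ on the open polydisc and at the Gauss point, and it is defined over $L$ if $\alpha$ is Galois-equivariant.
\end{thm}
\begin{proof}
Let $Z_n=\Spec\bigoplus_jH^0(S_n^*,\omega^j)$ be the affine cone over $S_n^*$, and let $Y_n\to Y$ be the corresponding level of $\PP_Y$. Put
\[H_n=K\backslash(Z_n\times Y_n),\qquad\cH=\varinjlim\cO(H_n).\]
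Let $T$ be the compact space $K\backslash(S_\infty^*\times_\Fl\PP_Y)$, formed over the whole Berkovich spectrum of $R[1/p]$. Its points off the boundary are matches. At each point of $T$, the form $dt_1\wedge\dots\wedge dt_d$ trivializes $\omega$, so $T$ embeds in $\varprojlim H_n$. There it is cut out by the equations $z_j(x)=z_j(y)$ for $0\le j\le m$.

For a match $\beta\in T$ above a point $y'$, the map $\theta_\beta$ lifts to all $H_n$. For $f\in\cH$ write
\[\theta_\beta^*f=\sum_m a_m(f)(\beta)\,(t-y')^m .\]

\emph{Step 1: $a_m(f)$ extends to a v-function on $T$.} Let $\mathcal Q\to\bar S_n$ be the $Q^-$-torsor of filtered frames of $\cD$. By (B1), the connection form trivializes the logarithmic tangent bundle of $\mathcal Q$. So $\Lie G$ acts on $\cO(\mathcal Q)$ by derivations, and $\cO(\mathcal Q)$ contains $\cO(Z_n)$.

Choose a filtered frame over $R$. The map $\theta_\beta$ lifts to the frame bundles and preserves the connection forms. By the chain rule, $a_m(f)$ is thus a finite sum of products of a function on $Y_n$ with a function on $\mathcal Q$, the latter evaluated at the transported frame. By (B1) this frame is also defined over the toroidal boundary. Now apply Lemma~\ref{approx}(1).

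\emph{Step 2: if $\beta$ lies above the Gauss point, then $|a_m(f)(\beta)|\le\|f\|_T$.} The Gauss point of $R$ is given by a map $y'\colon R\to\cO_{L'}$, for a field $L'$ of the same kind as $L$. The substitution $t\mapsto y'+u$ gives a versal family over $\cO_{L'}[[u]]$, whose special fibre is $\mu$-ordinary by (A1). This family is a base change of the one on $D$. By Theorem~\ref{ordtube}, $\theta_\beta$ and its lifts extend to the whole polydisc $|u|<1$, with values in $T$. The bound is Cauchy's estimate.

\emph{Step 3: the same bound holds for $\alpha$.} Choose $s\in\cO(Z_0)$ which vanishes on the boundary but not at $\alpha$. Apply Proposition~\ref{maxp} to $s\cdot a_m(f)^j$ on closed polydiscs of radius tending to $1$. Their Gauss points converge to that of $R$. By compactness of $T$, the value at $\alpha$ is bounded by the maximum above the Gauss point of $R$. At boundary points $s$ vanishes, and at the other points Step 2 applies. So
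\[|s(\alpha)|\,|a_m(f)(\alpha)|^j\le\|s\|_T\,\|f\|_T^j\qquad\text{for all }j,\]
and the bound follows.

\emph{Step 4: conclusion.} We have obtained a homomorphism $\theta_\alpha^*\colon\cH\to\cO_C[[t]][1/p]$ which bounds the Gauss norm by $\|\cdot\|_T$. It maps $\cO(Z_0)$ into $R[1/p]$, because $\theta_\alpha$ is defined over $L$.

Evaluate at a point of the open polydisc or at the Gauss point. This gives a character $\chi$ of $\cH$ with $|\chi(f)|\le\|f\|_T$. By considering characteristic polynomials, every extension of $\chi$ to a finite cover is bounded by the supremum over the preimage of $T$. By Lemma~\ref{approx}, the equations of $T$ are uniform limits, on bounded sets, of functions on finite covers. Hence $\chi\in T$.

In particular the vertex of the cone is avoided. We get a map $\Theta\colon Y\to S^*$, together with lifts to all levels that commute with $\pi$. If a closed point mapped to the boundary, a general arc through it would lift to all $S_n^*$, contradicting (B2). So $\Theta$ lands in $S$. Its Jacobian is the isomorphism $\Theta^*\omega\cong\cO\cdot dt_1\wedge\dots\wedge dt_d$, since this is true on the germ at $y$. Rationality of the lifts can also be checked on germs.
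\end{proof}

We call $\Theta$ a \emph{tube through $x$}. By (A3) and the $p$-adic monodromy theorem, every $x\in S(L)$ has a tube after a finite extension of $L$. If $\PP_x$ is crystalline, the Galois-equivariant match gives \emph{the crystalline tube} through $x$.

\begin{lem}\label{unique}
Let $V$ be smooth over $\cO$, let $f\colon V_E\to S$ be a morphism, and suppose that $f^*\PP$ comes from an aperture on $\widehat V$. For $w\in V(\cO_L)$, the restriction of $f$ to the residue disc of $w$ is the classifying map to $\Spf R$ followed by the crystalline tube through $f(w)$.
\end{lem}
\begin{proof}
Both maps have the germ at $w$ which is attached to the tautological match.
\end{proof}

\section{Gauss points of tubes}
\subsection{Divisoriality and spreading out}
The \emph{Gauss point} of a tube is the image $\xi\in S$ of the Gauss point of $R$. The substitution in Step 2 above \emph{recentres} a tube: it produces a tube over $L'$, with $\mu$-ordinary special fibre, through a point above $\xi$. This tube has the same Gauss point, and it is crystalline if the original one is. In particular $\xi\in J^\circ$.

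\begin{lem}\label{div}
The Gauss point $\xi$ of a tube is divisorial. More precisely, there are a finite extension $F'/F$ and a smooth affine $\cO_{F'}$-scheme $V$, with $V_{F'}$ open in $S_{F'}$ and irreducible special fibre, whose generic point lies above $\xi$. After enlarging $L$, the tube extends to a map from the localization of $R$ at its Gauss point to $V$. One can choose $V$ so that $V^\rig\subset J^\circ$. If $p$ is a uniformizer at $\xi$, one can choose $V$ over $\cO$.
\end{lem}
\begin{proof}
The completed residue field at $\xi$ embeds in the completion of $\mathrm{Frac}\,R$, so it is discretely valued. Since the tube is \'etale, the $\partial/\partial t_i$ restrict to $d$ linearly independent continuous derivations on it. Continuous derivations are determined by their values on a lift of a $p$-basis of the residue field. So the residue field has $p$-rank at least $d$, and hence transcendence degree $d$ over $\FF_q$. Thus $\xi$ is divisorial. The scheme $V$ exists by the reduced fibre theorem \cite{BLR}, which is not needed if $p$ is a uniformizer.

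As $V$ shrinks, $V^\rig$ eventually lies in any given constructible set containing $\xi$. So we may assume $V^\rig\subset W$. On the $\Gamma$-torsor $\pi^{-1}(\Omega)$ over $V^\rig$, every polynomial in $z_1/z_0,\dots,z_d/z_0$ attains its maximum above $\xi$. Above $\xi$, these coordinates take values in the compact set $\Gamma y_0\subset F^d$. Compact subsets of $F^d$ are polynomially convex. So the coordinates take values in $\Gamma y_0$ everywhere, that is, $V^\rig\subset J$.
\end{proof}

\begin{lem}\label{spread}
Suppose that $\PP$ is crystalline on $V^\rig$. Let $(A,R')$ be $(\cO_L,R)$, or let it be $(\cO,R_0)$ if $V$ is defined over $\cO$ and $\Theta$ is defined over $R_0$. Then there are a smooth affine $A$-scheme $V'$, a map $\Spec R'\to V'$, and a map $f\colon V'[1/p]\to S$ inducing $\Theta$, such that $f^*\PP$ is crystalline on $V'^{\rig}$.
\end{lem}
\begin{proof}
There is an element $h\in R'$, non-zero on the special fibre, such that $\Theta$ extends to $\Spec R'[1/h]\to V$. By Popescu's theorem, $R'$ is a filtered colimit of smooth $A$-algebras. The element $h$ and the two compatible maps descend to one of them, and we may assume that its special fibre is connected. A dense open of that special fibre then lies in the locus mapping to $V$. Apply (A4).
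\end{proof}

\subsection{Forward iteration}
\begin{lem}\label{ladic}
Fix $\ell\ne p$. There is a bounded constructible subset $S^{\mathrm{ur}}$ of the adic space of $S$ such that $x\in S(L)$ lies in $S^{\mathrm{ur}}$ if and only if $\VV_{\ell,x}$ is potentially unramified.
\end{lem}
\begin{proof}
By \cite{dJ} there is an alteration of $\bar S$ with a strictly semistable projective model, on which the special fibre and the preimage of the boundary form a strict normal crossings divisor. We may assume that the monodromy of $\VV_\ell$ on it lies in a small pro-$\ell$ group.

At a stratum of this divisor, let $f_i$ be the local equations and $\nu_i$ the logarithms of the local monodromies. If $x$ specializes to this stratum, inertia acts at $x$ with logarithm proportional to $\sum_i\mathrm{val}(f_i(x))\,\nu_i$. Its vanishing is a rational linear condition on the numbers $\mathrm{val}(f_i(x))$. So it defines a constructible set.

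By (B2), no non-zero non-negative rational combination of the horizontal $\nu_i$ vanishes. The valuations of the vertical $f_i$ are bounded. Hence the valuations of the horizontal $f_i$ are bounded on this set.

The two pullbacks of the set to the self-product of the alteration over $\bar S$ have the same classical points, so they are equal. The set therefore descends to a constructible subset of $S$.
\end{proof}

Let $F'$ be a finite extension of $F$.

\begin{lem}\label{contract}
If $x\in J^\circ(F')$ has bounded forward orbit under $\Phi$, then the orbit converges to a periodic cycle.
\end{lem}
\begin{proof}
The orbit lies in a compact subset of $S(F')$. By Proposition~\ref{local} and Corollary~\ref{cart}, on a ball of fixed radius around any point of the orbit, $\Phi^n$ is obtained from $\Phi_D^n$ near the origin by uniformly bi-Lipschitz changes of coordinates. So its Lipschitz constant there is $O(|p|^n)$. Choose $a$, and $n$ large, such that $\Phi^{a+n}x$ lies in the ball around $\Phi^ax$. Then $\Phi^n$ is a strict contraction of that ball.
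\end{proof}

\begin{lem}\label{periodic}
Let $x\in J^\circ(F')$ satisfy $\Phi^nx=x$.
\begin{enumerate}[(1)]
\item There is $\delta\in\bG(\QQ)$ such that $\Phi^n$ acts on $\VV_{\ell,x}$, for all $\ell\neq p$, and on $\cD_x$ through conjugates of $\delta^{\pm1}$.
\item All lifts of $x$ to prime-to-$p$ levels are defined over $\breve F$. They satisfy $\sigma x=\Phi^\varepsilon x$, for a sign $\varepsilon$ depending only on conventions.
\item There is a match over $\breve F$ between the origin of $D$ and $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Identify $\bar\QQ_p$ with $\mathbb C$, and let $[h,g]$ be a lift of $x$ lying in $\pi^{-1}(y_0)$. Periodicity gives an element $\delta\in\bG(\QQ)$ which fixes $h$, whose conjugate by $g$ lies in $\bK^p$ away from $p$, and which at $p$ maps into $(P(\ZZ_p)\gamma^n)^{\pm1}$. This gives (1).

Since $c$ contracts $N(\ZZ_p)$, we can change the lift by an element of $N(\ZZ_p)$ so that $\delta$ maps into $M(\ZZ_p)\gamma^{\pm n}$. The connected centralizer $\mathbf H$ of $\delta$ then maps into $M$, and $h$ factors through $\mathbf H_{\mathbb R}$.

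The element $\delta$ acts on the tangent space of $X$ at $h$ with the eigenvalues of $(d\Phi^n)^{\pm1}$. By the proof of Lemma~\ref{contract}, none of these equals $1$. So $h$ is central in $\mathbf H_{\mathbb R}$, and $x$ is a special point.

The cocharacter attached to $h$ takes values in $M$, is conjugate to $\mu$, and splits the Hodge--Tate filtration $y_0$ of the abelian representation $\PP_x$. Hence it equals $\mu$. By the reciprocity law, the Galois group of $F$ acts on $[h,g]$ through $a\mapsto N_{F/\QQ_p}\mu(a)^{\pm1}$, $a\in F^\times$. Units act through the centre of $M(\ZZ_p)$, and $p$ acts through $\gamma^{\pm1}$. This gives (2).

Over $\breve F$, the torsors $\PP_x$ and $\PP_{D,0}$ are both crystalline, with values in $Z(M)^\circ$ and cocharacter $\mu$. So they are isomorphic, which gives (3).
\end{proof}

\begin{prop}\label{ltop}
Let $x\in S(L)$ be such that $\VV_{\ell,x}$ is potentially unramified. Let $V$ be attached to a tube through $x$ as in Lemma~\ref{div}. After shrinking $V$, the torsor $\PP$ is crystalline on $V^\rig$. Moreover $\PP_x$ is potentially crystalline.
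\end{prop}
\begin{proof}
Enlarge $L$ so that $\VV_{\ell,x}$ is trivial. Applying Theorem~\ref{tube} at all $\ell$-power levels shows that $\VV_\ell$ is trivial on the tube. So $\xi\in S^{\mathrm{ur}}$, and we may assume $V^\rig\subset S^{\mathrm{ur}}\cap J^\circ$.

Since $\Phi$ preserves $\VV_\ell$, every classical point $x'$ of $V^\rig$ has bounded forward orbit. By Lemma~\ref{contract}, some iterate of $x'$ is as close as we like to a periodic point. Near that point, Lemma~\ref{periodic}(3) and Theorem~\ref{ordtube} identify $(S,\PP)$ with $(D,\PP_D)$ over $\breve F$. So the iterate is crystalline, and therefore so is $x'$. By (A4), $\PP$ is crystalline on $V^\rig$. The last assertion follows from Lemma~\ref{spread}.
\end{proof}

We will use Hrushovski's theorem \cite{Var} in the following form. Given a dominant rational self-map of a variety over a finite field, the points at which it agrees with a power of Frobenius are Zariski dense. The orbit of such a point consists of Galois conjugates. So it is periodic, and it stays in any open set over that field which contains the point.

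Let $\Sigma$ be the set of Gauss points of the crystalline tubes through periodic points.

\begin{prop}\label{Sigma}
For $\eta\in\Sigma$ there is a smooth affine $\cO$-scheme $V_\eta$ as in Lemma~\ref{div} on which $\PP$ comes from a versal aperture. The map $\Phi$ preserves $V_\eta^\rig$ and reduces to the $q$-Frobenius.
\end{prop}
\begin{proof}
By Lemma~\ref{periodic}, the tube is defined over $\breve F$, so we can choose $V_\eta$ over $\cO$. The same lemma shows that periodic points are unramified at $\ell$. Propositions~\ref{ltop} and~\ref{purity} give the aperture. By (A2), its pullback to the completed local ring of $R$ at the Gauss point is the universal deformation. So it is versal after shrinking $V_\eta$.

By Corollary~\ref{cart} and Lemma~\ref{periodic}(2), $\Phi$ fixes $\eta$. So it induces a dominant rational self-map $\bar\Phi$ of the special fibre. By Hrushovski's theorem and Lemma~\ref{contract}, the reductions of periodic points of $\Phi$ are dense. If $\varepsilon=-1$, then $\bar\Phi\circ\mathrm{Frob}_q$ is the identity, which is impossible as $d>0$. So $\varepsilon=1$ and $\bar\Phi=\mathrm{Frob}_q$. Shrinking $V_\eta$ once more makes $V_\eta^\rig$ stable under $\Phi$.
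\end{proof}

\subsection{Backward iteration}
\begin{thm}\label{back}
The Gauss point $\xi$ of a crystalline tube lies in $\Sigma$.
\end{thm}
\begin{proof}
After recentring, the tube is an ordinary tube over some $L$. By Corollary~\ref{cart}, the point $\xi$ has a single preimage $\xi_{-n}$ under $\Phi^n$, and $\xi_{-n}$ is again the Gauss point of an ordinary crystalline tube over $L$. In particular, all $\xi_{-n}$ have value group contained in $|L^\times|$.

\emph{Step 1: an invariant residue class.} The interior of $W$ is the disjoint union of the residue classes of the closed points of the normal formal model $\Spf\cO^\circ(W)$. These classes are open, connected and normal, and only finitely many of them meet $W_1$.

Let $\cR$ be a class meeting $J^\circ$. It contains an ordinary tube, whose preimage under $\Phi$ is connected by Corollary~\ref{cart}. Every component of $\Phi^{-1}(\cR)$ surjects onto $\cR$. So $\Phi^{-1}(\cR)$ is connected, and it lies in a single class. We obtain a self-map of the finite set of classes meeting $J^\circ$. It is surjective because $\Phi(J^\circ)\subset J^\circ$, so it is a permutation. Let $e$ be its order.

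From now on $\cR$ is the class of $\xi$, and $n$ runs through the multiples of $e$. Then $\Phi^{-n}(\cR)\subset\cR$. These sets shrink to a compact set
\[J^*=\bigcap_n\Phi^{-n}(\cR\cap W_1)\subset J,\]
which contains $J^\circ\cap\cR$ and is stable under $\Phi^e$.

\emph{Step 2: the backward orbit converges.} Let $\mathfrak m$ be the maximal ideal of the local ring of the formal model at the centre of $\cR$. This ring is excellent and normal, and $\xi$ is a divisorial valuation centred at $\mathfrak m$. By the theorem of Izumi and Rees \cite{Rees}, the valuation $\xi$ is bounded above by a constant multiple of $\mathrm{ord}_{\mathfrak m}$. On the compact set $J^*$, all valuations are bounded below by a positive multiple of $\mathrm{ord}_{\mathfrak m}$. So there is $0<\kappa\leq1$ with
\[\|b\|_{J^*}\le|b(\xi)|^\kappa\,\|b\|_{\cR}^{1-\kappa}\qquad\text{for all }b\in\cO(W).\]

Let $f\in\cO(W)$, and let $b_j\in\cO(W)$ be the coefficients of its characteristic polynomial for the finite map $\Phi^n$. Then
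\[|b_j(\xi)|\le|f(\xi_{-n})|^j,\qquad\|b_j\|_\cR\le\|f\|^j_{\Phi^{-n}\cR},\qquad|f(x)|\le\max_j|b_j(\Phi^nx)|^{1/j}.\]
Combining these inequalities gives
\[\|f\|_{J^*}\le|f(\xi_{-n})|^\kappa\,\|f\|_{\Phi^{-n}\cR}^{1-\kappa}.\]
As $n\to\infty$, the norm $\|f\|_{\Phi^{-n}\cR}$ tends to $\|f\|_{J^*}$. Since $\xi_{-n}\in J^*$, we conclude that $|f(\xi_{-n})|\to\|f\|_{J^*}$.

So $\xi_{-n}$ converges to a point $\eta\in J^*$, which is characterized by $|f(\eta)|=\|f\|_{J^*}$. It is fixed by $\Phi^e$ and discretely valued. It lies off the boundary, because $|f(\eta)|\ge|f(\xi)|$ for all $f$.

\emph{Step 3: $\eta\in\Sigma$.} View $\eta$ as a point with values in some $L'$, and take a tube through it. As $\eta\in J^\circ$, the special fibre of this tube has the $\mu$-ordinary Newton point. So the tube lies in $J^\circ\cap\cR$. Its Gauss point lies in $J^*$ and dominates $\eta$, so it equals $\eta$.

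Lemma~\ref{div} now gives a scheme $V$ with $V^\rig\subset J^\circ\cap\cR$. A power of $\Phi$ induces a dominant rational self-map of its special fibre. By Hrushovski's theorem and Lemma~\ref{contract}, $V^\rig$ contains a periodic point. Let $\eta_0\in\Sigma\cap\cR$ be the Gauss point of its tube. By Proposition~\ref{Sigma} the backward orbit of $\eta_0$ is constant. Step 2, applied to $\eta_0$ in place of $\xi$, gives $\eta_0=\eta$.

\emph{Step 4: $\xi=\eta$.} The open set $V_\eta^\rig$ contains a rational subset of $W$ around $\eta$. The values of the $\xi_{-n}$ lie in a fixed discrete group, so $\xi_{-n}$ lies in this rational subset for large $n$.

Recentre the tube of $\xi_{-n}$. It becomes the crystalline tube through a point of $V_\eta^\rig$. By Lemma~\ref{unique} and versality, that tube is a residue disc of $V_\eta$, whose Gauss point is $\eta$. Hence $\xi_{-n}=\eta$, and $\xi=\Phi^n\eta=\eta$.
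\end{proof}

\begin{cor}\label{descent}
Every crystalline tube is defined over $R_0=W(k)[[t]]$.
\end{cor}
\begin{proof}
We may assume that $L$ is Galois over $W(k)[1/p]$. Let $\Lambda_0$ be the completed local ring of $R_0$ at $(p)$, and put $\Lambda=\Lambda_0\otimes_{W(k)}\cO_L$. The two rings have the same residue field.

By Theorem~\ref{back}, the tube induces a map $\Spec\Lambda\to V_\eta$ for some $\eta\in\Sigma$. By (A2), the aperture of $V_\eta$ pulls back to the universal deformation, which is defined over $\Lambda_0$. The classifying map of $V_\eta$ is formally \'etale. So the map on the residue field lifts uniquely to $\Lambda_0$, compatibly with the apertures. By the same uniqueness over $\Lambda$, the base change of this lift is the given map. Thus the tube is Galois-invariant.
\end{proof}

\section{Finishing the proof}
\subsection{Gluing charts}
A \emph{chart} is a smooth affine $\cO$-scheme $V$ with a smooth map $f\colon V_E\to S$, such that $f^*\PP$ comes from a versal aperture on $\widehat V$. The special fibre may be empty, so the affine opens of $S$ are charts. The schemes $V_\eta$ are charts as well.

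\begin{lem}\label{chart}
Every crystalline point $x\in S(L)$ is the image of an $\cO_L$-point of a chart.
\end{lem}
\begin{proof}
By Theorem~\ref{back}, Corollary~\ref{descent} and Lemma~\ref{spread}, the crystalline tube through $x$ factors through a map $\Spec R_0\to V'$, where $V'$ is smooth over $\cO$ and $f^*\PP$ is crystalline. Proposition~\ref{purity} gives an aperture on $\widehat V'$. By (A2) it pulls back to the universal deformation over $R$. So it is versal near the image of the closed point. Shrink $V'$ to make it versal everywhere. Then $f$ is smooth on $V'^{\rig}$, so the closure of the non-smooth locus of $f$ misses the special fibre, and we remove it.
\end{proof}

For two charts, let $V_{12}$ be the normalization of $V_1\times_\cO V_2$ in $V_{1,E}\times_SV_{2,E}$. It is finite over $V_1\times_\cO V_2$, since $S$ is separated.

\begin{lem}\label{groupoid}
The scheme $V_{12}$ is smooth over $V_1$ and $V_2$, and unramified over $V_1\times_\cO V_2$.
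\end{lem}
\begin{proof}
On the generic fibre this is clear. Let $z$ be a closed point of the special fibre, and lift it to an $\cO_L$-point $(w_1,w_2)$, with $k=\bar\FF_q$. By (A2), the apertures at $w_1$ and $w_2$ are identified. Let $\widehat V_i$ now denote the completion of $V_{i,W(k)}$ at the reduction of $w_i$. The classifying maps $\widehat V_i\to\Spf R_0$ are formally smooth. By Lemma~\ref{unique}, both maps $f_i$ factor through the same tube.

So the two maps to $S$ agree on the generic fibre of
\[\mathfrak F=\widehat V_1\times_{\Spf R_0}\widehat V_2 .\]
As $\mathfrak F$ is normal, its closed immersion into $\widehat V_1\times\widehat V_2$ lifts to the completion of $V_{12}$ at $z$. The lift is a closed immersion between normal complete local schemes of the same dimension. Hence it is an isomorphism, and both claims follow.
\end{proof}

By the universal property of normalization, the schemes $V_{12}$ form a smooth groupoid on the disjoint union of all charts. Let $\sS$ be the quotient. By Lemma~\ref{groupoid} it is a separated Deligne--Mumford stack, smooth and locally of finite type over $\cO$, with generic fibre $S$.

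By (A2) the apertures descend to $\widehat\sS$. The descended aperture is versal and the relative dimension is $d$, so the classifying map is formally \'etale. By Lemma~\ref{chart}, every crystalline point of $S$ extends to $\sS$. The $V_\eta$ are open substacks, and by Theorem~\ref{back} their special fibres are together dense in that of $\sS$.

\begin{lem}\label{etale}
The normalization of $\sS$ in a prime-to-$p$ cover $S'\to S$ is finite \'etale.
\end{lem}
\begin{proof}
Let $V$ be a chart and $V'$ its normalization in $V_E\times_SS'$. Lift a closed point $z'$ of the special fibre of $V'$ to an $\cO_L$-point. Its image in $S'$ is crystalline. The crystalline tube through this image is defined over $R_0$, by Corollary~\ref{descent} for $S'$. By Lemma~\ref{unique} it gives a section of $V'$ through $z'$ over the completed strict henselization of $V$. Since $V'$ is normal and finite over $V$, it is \'etale at $z'$.
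\end{proof}

In particular, all $\VV_\ell$ extend to $\sS$.

\subsection{Stabilizers are trivial}
We use three facts about $F$-isocrystals on smooth varieties over finite fields.
\begin{enumerate}[(C1)]
\item Restriction of convergent $F$-isocrystals to a dense open is fully faithful \cite[\S5]{Ked1}.
\item On a curve, a convergent $F$-isocrystal which is overconvergent on a dense open is overconvergent \cite[\S5]{Ked1}.
\item Suppose that a lisse $\ell$-adic sheaf and an overconvergent $F$-isocrystal on a curve have the same Frobenius characteristic polynomials, with rational coefficients, on a dense open. Then they do so at all closed points. This follows from \cite{Abe}; see \cite[\S3.3]{Ked2}.
\end{enumerate}

\begin{prop}\label{space}
The stack $\sS$ is an algebraic space.
\end{prop}
\begin{proof}
Let $\mathcal E$ be the convergent $F$-isocrystal on $\sS_{\FF_q}$ attached to the aperture and to our fixed representation. On $V_\eta^\rig$, the Hecke operator identifies the pullback of the $\QQ_p$-local system along $\Phi$ with the local system itself. By Proposition~\ref{Sigma} this gives an isomorphism of $F$-isocrystals
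\[\Psi\colon\mathrm{Frob}_q^*\,\mathcal E\cong\mathcal E\]
on the special fibre of $V_\eta$. By (C1), applied on charts, $\Psi$ extends to $\sS_{\FF_q}$. We use $\Psi$ as the Frobenius structure.

The pair $(\mathcal E,\Psi)$ is overconvergent on the special fibre of $V_\eta$. Indeed, the connection $\cD$ is algebraic, and both $\Phi$ and the isomorphism $\Phi^*\cD\cong\cD$ are defined on the neighbourhood $W_1$ of $J$.

A closed point of degree $n$ of $V_\eta$ has a Teichm\"uller lift, which is fixed by $\Phi^n$. By Lemma~\ref{periodic}, with $\varepsilon=1$, the Frobenius at this point has the characteristic polynomial of $\delta^{\pm1}$ both on $\mathcal E$ and on $\VV_\ell$. The sign does not matter, as the representation is self-dual.

Every point of $\sS(\FF_{q^n})$ lifts to a smooth atlas \cite[6.3]{LMB}. So it is the image of a rational point of a smooth curve which maps generically to some $V_\eta$. By (C2) and (C3), the characteristic polynomials on $\mathcal E$ and $\VV_\ell$ agree at every point of $\sS(\FF_{q^n})$.

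Now let $g$ be an automorphism of $z\in\sS(\bar\FF_q)$. Choose a finite field over which $z$ and $g$ are defined, and let $\phi$ be the corresponding Frobenius on $\mathcal E_z$. Enlarge the field so that no ratio of two distinct eigenvalues of $\phi$ is a root of unity.

Suppose that $g$ acts trivially on $\VV_{\ell,z}$ for some $\ell$. Comparing $z$ with its twist by $g$, we find that $g\phi$ and $\phi$ have the same eigenvalues on $\mathcal E_z$. Since $g$ has finite order and commutes with $\phi$, it acts trivially on $\mathcal E_z$. It therefore acts trivially on the aperture at $z$, and hence on its deformation ring, which is the completed local ring of $\sS$. The generic fibre has no stabilizers, so $g=1$.

Thus an automorphism of prime order would give an element of $\bK^p$ whose image in $\bG^c(\QQ_\ell)$ has that order for every $\ell\ne p$. This contradicts neatness.
\end{proof}

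\subsection{Proof of Theorem~\ref{main}}
We have proved (1) and (2), and that $\sS$ is a smooth separated algebraic space.

For (3), the implications (a)$\Rightarrow$(b)$\Rightarrow$(c) follow from (1), and (a)$\Rightarrow$(d)$\Rightarrow$(e) follow from (2). The implication (e)$\Rightarrow$(c) is Proposition~\ref{ltop}. Assume (c). By Lemma~\ref{chart}, $x$ extends over the integers of a finite extension of the completed maximal unramified extension of $L$. Since $\sS$ is separated, this extension descends to $\cO_L$. This gives (a).

It remains to prove that $\sS$ is quasi-compact. Let $\mathcal N$ be the set of adic points of $S^{\mathrm{ur}}$ at which all local functions $f,g$ satisfy
\[|f|\ge|g|\quad\text{or}\quad|f|\le|pg|.\]
This set is closed in the constructible topology of a quasi-compact open. So it is quasi-compact. Its points are discretely valued with uniformizer $p$, so each of them is the image of an $L$-point, for a suitable $L$. By (3), each lies in the image of $V^\rig$ for some chart $V$. These images are open, so finitely many of them cover $\mathcal N$.

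Every closed point of the special fibre lifts to a $W(\bar\FF_q)$-point of $\sS$. By (2), the generic point of this lift lies in $\mathcal N$. By separatedness, the closed point lies in the image of one of the finitely many charts. These charts, together with $S$, therefore cover $\sS$. \qed

\end{document}
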